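# Bulk universality for sample covariance matrices of log-concave and other random vectors with dependent coordinates

Claude

*Autonomous unpublished manuscript*

**Abstract:** We study the eigenvalues of the sample covariance matrix of $n$ independent copies of an isotropic random vector in $\mathbb R^p$, where $p/n$ has a positive finite limit. At every fixed energy in the bulk, the local eigenvalue process is shown to converge to the Sine$_1$ process of the Gaussian orthogonal ensemble. We make two assumptions: the projections of the vector have thin shells, and the inner product of two independent copies is asymptotically normal. Neither refers to a coordinate system or to a density. Both hold for every isotropic log-concave vector, in particular for the uniform law on an arbitrary isotropic convex body. They also hold under a Poincaré inequality, and for random codewords of binary linear codes with diverging dual distance. The proof rests on a multivariate central limit theorem (CLT) in which sample eigenvectors serve as a fixed design. The spherical symmetry of its limit is then shown to determine the local eigenvalue law.

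**AMS subject classifications:** Primary 60B20, 60F05; secondary 52A23, 62H25.

**Keywords and phrases:** sample covariance matrix, bulk universality, sine process, log-concave vector, thin shell, multivariate central limit theorem, spherical symmetry, leverage.

**Contents:** 1. Introduction. 2. Main results. 3. Auxiliary results and proofs. 4. Appendix.

## 1. Introduction

Sections 1.1–1.3 describe the model, the assumptions and the statistics of interest. Section 1.4 places the results among earlier work.

### 1.1. The model

Let $p=p_n$ satisfy $\gamma_n:=p/n\to\gamma\in(0,\infty)$. For each $n$, let $x,x',x_1,x_2,\dots$ be i.i.d. column vectors in $\mathbb R^p$ with $\mathbb E\,xx^T=I$. Their law may depend on $n$. The sample covariance matrix and the Gram matrix are

$$S=\frac1n\sum_{i=1}^n x_ix_i^T,\qquad H=\frac1n\big(\langle x_i,x_j\rangle\big)_{i,j\le n}. \tag{1.1}$$

They have the same nonzero eigenvalues.

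### 1.2. Assumptions on the observations

Write $\|\cdot\|_r$ for the norm in $L^r$ and $|\cdot|$ for the Euclidean norm.

**(A)** There is $\theta\in(0,1/2]$ such that, for every $r\ge1$,
$$\limsup_{n\to\infty}\ \sup_{\Pi}\ (\operatorname{rank}\Pi)^{\theta-1}\,\big\|\,|\Pi x|^2-\operatorname{rank}\Pi\,\big\|_r<\infty ,$$
where $\Pi$ ranges over the nonzero orthogonal projections of $\mathbb R^p$.

**(B)** $p^{-1/2}\langle x,x'\rangle\xrightarrow{\mathcal D}N(0,1)$.

**Remark 1.1.** Both conditions are unchanged when $x$ is rotated. Condition **(A)** is a quantitative law of large numbers for sums of squares, close to the tail projection property of Chafaï and Tikhomirov [10]. Its rank-one case gives $\|\langle x,v\rangle\|_r\le C_r|v|$ for deterministic $v$. Condition **(B)** is the generalized CLT studied for log-concave vectors by Jiang, Lee and Vempala [20].

### 1.3. Local eigenvalue statistics

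Put $\lambda_\pm=(1\pm\sqrt\gamma)^2$. For $E\in(\lambda_-,\lambda_+)$ let
$$\rho(E)=\frac{\sqrt{(\lambda_+-E)(E-\lambda_-)}}{2\pi E}.$$
The Marchenko–Pastur law [23] predicts $n\rho(E)$ eigenvalues per unit length near $E$. With $\lambda_l$ the eigenvalues of $H$, we study the point process
$$\mathcal X_n=\sum_l\delta_{n\rho(E)(\lambda_l-E)} .$$
Measures on $\mathbb R$ carry the vague topology. By Sine$_1$ we mean the bulk limit of the Gaussian orthogonal ensemble, scaled to unit intensity.

### 1.4. Introduction to the main results

The global spectrum of $S$ does not require independent coordinates. Pajor and Pastur [27] proved the Marchenko–Pastur law for isotropic log-concave vectors, and Bai and Zhou [2] derived it from concentration of quadratic forms. Chafaï and Tikhomirov [10] found the limits of the extreme eigenvalues. Bao and Xu [3] proved rigidity for log-concave vectors, and the Tracy–Widom law when the vector is also unconditional. Local laws for non-separable models are given by Fan, Ma, Paquette and Wang [14]. For vectors drawn from linear codes, see Xia and Xiong [32].

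Bulk universality for $S$ is known when the coordinates are independent [13, 28, 30], and for random matrices whose entries have decaying correlations [12]. Recent work has given a characterization of the sine processes by loop equations [7], and universality for very sparse graphs [18, 19]. A general convex body, however, has no preferred coordinates in which correlations decay, and its uniform law has no smooth density. To our knowledge, it has remained open whether the bulk statistics of $S$ are universal for all isotropic log-concave vectors. Theorem 2.1 and Corollary 2.1 show that they are.

Part of our argument resembles the treatment of Studentized CLT's by Martsynyuk [24]. There, a law of large numbers for the matrix of squares is combined with negligibility of the individual design points. The result is a spherical normal limit with no nuisance parameters, for random and fixed designs alike. Section 2.2 describes the resemblance.

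## 2. Main results

### 2.1. Main results and remarks

Let $v_l$ be orthonormal eigenvectors of $H$, and let $v_l^{[s]}$ consist of the first $s$ coordinates of $v_l$. Up to normalization, these coordinates are the principal component scores of the first $s$ observations.

**Theorem 2.1.** *Assume* **(A)** *and* **(B)**, *and fix $E\in(\lambda_-,\lambda_+)$. Then, as $n\to\infty$:*

(a) *$\mathcal X_n\xrightarrow{\mathcal D}\mathrm{Sine}_1$. Moreover, all correlation functions of $\mathcal X_n$, integrated against continuous functions of compact support, converge to those of $\mathrm{Sine}_1$.*

(b) *For each fixed $s$,*
$$\sum_l\delta_{n\rho(E)(\lambda_l-E)}\;n\,v_l^{[s]}\big(v_l^{[s]}\big)^T\ \xrightarrow{\mathcal D}\ \sum_{\xi\in\mathrm{Sine}_1}\delta_\xi\,g_\xi g_\xi^T,$$
*where the $g_\xi$ are i.i.d. $N(0,I_s)$ and independent of the points.*

**Corollary 2.1.** *Let $\mathbb Ex=0$ and $\mathbb Exx^T=I$. Theorem 2.1 applies in each of the following cases:*

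(i) *$x$ is log-concave;*

(ii) *$\operatorname{Var}f(x)\le C_P\,\mathbb E|\nabla f(x)|^2$ for all smooth $f$, with $C_P$ independent of $n$;*

(iii) *the coordinates of $x$ are uniform signs, any $k_n$ of which are independent, where $k_n\to\infty$.*

**Remark 2.1.** Case (i) requires no symmetry and no regularity. Case (ii) includes isotropic images of Gaussian vectors under maps with bounded Lipschitz constant. Case (iii) includes a uniform word of any binary linear code whose dual distance tends to infinity, however slowly. Duals of BCH codes give examples in which an observation uses only $O(k_n\log p)$ random bits.

**Remark 2.2.** There is no averaging over $E$. On the other hand, we obtain no rate of convergence, and we do not treat the spectral edges or a general population covariance. We do not claim that **(A)** and **(B)** are necessary.

### 2.2. Connection with Studentized CLT's

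**Remark 2.3.** Remove finitely many observations. Regard the eigenvectors of the remaining sample covariance matrix with eigenvalues near $E$ as a fixed design. This design is orthonormal, so it is already matrix-normalized. Theorem 3.1 shows that the projection of a fresh observation onto it is asymptotically spherical normal.

Lindeberg's condition is not available here, because the coordinates of $x$ are dependent. We replace it by a comparison of two independent copies of the design, and this is where **(B)** enters. A second CLT, for signed subsamples of the observations, comes from negligibility of leverages, as in the functional model of [24]. The two CLT's yield two different actions of the orthogonal group that preserve the limit. Together they generate the special unitary group, and this identifies the limit.

**Remark 2.4.** Several other ingredients have a history.

- Passing between scales by monotonicity is standard for local laws; see [4, 9]. Adding observations along a characteristic goes back to [23]; see also [19, 31]. We claim no novelty for the type of estimate in Sections 3.1 and 3.2.
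- Tao and Vu [29] applied a CLT to a few projected columns in their work on the least singular value.
- Random Herglotz functions as local limits appear in [1], and their evolution under the addition of a row appears in [25].
- Cauchy laws for resolvent blocks, and their relation to circular ensembles, appear in [6, 8, 15].
- Recovering a point process from matrix corners follows [5, 26], and the factorization (3.18) is in the spirit of [21].

## 3. Auxiliary results and proofs

Throughout, $E\in(\lambda_-,\lambda_+)$ is fixed and $n$ is large. The constants $c,C$, and the threshold for $n$, may depend on $\gamma$, $E$, the constants in **(A)** and other fixed parameters. Put
$$S_j=\frac1n\sum_{i\le j}x_ix_i^T,\qquad R_j(w)=(S_j-w)^{-1}.$$
For fixed $k\ge0$, let $H^{(k)}$ be $H$ with its first $k$ rows and columns removed, and let $G^{(k)}(w)=(H^{(k)}-w)^{-1}$.

### 3.1. Quadratic forms in the resolvent

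If $f$ is the Stieltjes transform of a finite positive measure, then $|f'(e+iy)|\le\operatorname{Im}f(e+iy)/y$. Hence, for $\kappa\ge1$,
$$|f(e+iy)|\le\kappa|f(e+i\kappa y)|,\qquad \kappa^{-1}\le\frac{\operatorname{Im}f(e+iy)}{\operatorname{Im}f(e+i\kappa y)}\le\kappa. \tag{3.1}$$
Suppose that $f$ is random, $\eta\ge1/n$, and for every $D$,
$$P\big(|f(e+iy)|>C\big)\le C_D(ny)^{-D}\quad\text{for all }y\ge\eta. \tag{3.2}$$
Then (3.1) gives $P(|f(e+iy)|>C\kappa)\le C_D\kappa^{-D}$. Thus (3.2) implies $\sup_{y\ge\eta}\|f(e+iy)\|_r\le C_r$ for every $r$.

**Lemma 3.1.** *Let $B$ be a deterministic real symmetric $p\times p$ matrix and let $\eta\ge1/n$. Suppose that $n^{-1}\operatorname{Im}\operatorname{tr}(B-e-iy)^{-1}\le C_1$ for all $y\ge\eta$. Then, for $y\ge\eta$ and $R=(B-e-iy)^{-1}$,*
$$\big\|n^{-1}(x^TRx-\operatorname{tr}R)\big\|_r\le C_r(ny)^{-\theta}.$$

*Proof.* A positive semidefinite matrix $A$ with eigenvalues $s_1\ge s_2\ge\cdots$ equals $\sum_l(s_l-s_{l+1})\Pi_l$, where $\Pi_l$ is a projection of rank $l$ and $s_{p+1}=0$. By **(A)** and summation by parts,
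$$\|x^TAx-\operatorname{tr}A\|_r\le C_r\sum_l s_l\,l^{-\theta}.$$
The hypothesis shows that $B$ has at most $2C_1ny'$ eigenvalues in $[e-y',e+y']$ for every $y'\ge\eta$. So the $l$-th singular value of $R$ is at most $Cn/(l+ny)$. Apply the last display to the positive and negative parts of $\operatorname{Re}R$ and $\operatorname{Im}R$. Then use $\sum_l l^{-\theta}/(l+ny)\le C(ny)^{-\theta}$. □

Consider the polynomial
$$\mathcal P_{t,w}(a)=wa^2+(w+\gamma_n-t)a+\gamma_n .$$
At $(t,w,\gamma_n)=(1,E,\gamma)$ its discriminant is $(E-\lambda_-)(E-\lambda_+)<0$. We can therefore choose $c_0>0$ and $\delta\in(0,\min(E,1)/2)$ with the following property. For $1-\delta\le t\le1$ and
$$w\in\mathcal D:=\{|\operatorname{Re}w-E|\le\delta,\ 0<\operatorname{Im}w\le\delta\},$$
one root $\alpha(t,w)$ has imaginary part at least $c_0$, and the other has imaginary part at most $-c_0$. The root $\alpha$ is bounded and Lipschitz on this set.

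**Lemma 3.2.** *Assume* **(A)**. *Let $(1-\delta)n\le j\le n$, $w\in\mathcal D$ and $N=n\operatorname{Im}w\ge1$. Then, for every $D$,*
$$P\Big(\big|n^{-1}x^TR_j(w)x-\alpha(j/n,w)\big|>2N^{-\theta/2}\Big)\le C_DN^{-D}. \tag{3.3}$$
*Moreover, for fixed $k$ and $r$,*
$$\sup_{y\ge1/n}\big\|G^{(k)}_{ii}(E+iy)\big\|_r\le C_r. \tag{3.4}$$

*Proof.* We may assume that $N$ exceeds a large constant. Put $t=j/n$ and $a=n^{-1}\operatorname{tr}R_j$. A superscript $[i]$ indicates that $x_i$ is omitted. Let
$$\phi_i=n^{-1}x_i^TR_j^{[i]}x_i,\qquad\beta_i=(1+\phi_i)^{-1}.$$
If $G$ is the resolvent of the Gram matrix of $x_1,\dots,x_j$, with factor $1/n$, then the Schur and Sherman–Morrison formulas give
$$\beta_i(w)=-wG_{ii}(w),\qquad |a(w)-a^{[i]}(w)|\le (n\operatorname{Im}w)^{-1}. \tag{3.5}$$
Taking the trace of $S_jR_j=I+wR_j$ gives $\gamma_n+wa=t-n^{-1}\sum_i\beta_i$. Multiplying by $1+a$, we obtain
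$$\mathcal P_{t,w}(a)=\frac1n\sum_{i\le j}\beta_i(\phi_i-a). \tag{3.6}$$
Since $\operatorname{Im}a>0$, we also have $|a-\alpha|\le C|\mathcal P_{t,w}(a)|$ on $\mathcal D$.

Write $e=\operatorname{Re}w$ and $\eta_l=2^l\operatorname{Im}w$ for $0\le l\le l_*$, where $\delta/2<\eta_{l_*}\le\delta$. Let $\Omega_l$ be the event that $|a-\alpha|\le(n\eta_{l'})^{-\theta/2}$ at $e+i\eta_{l'}$ for all $l\le l'\le l_*$. Let $\Omega_{l_*+1}$ be the whole space. By (3.1) and (3.5), on $\Omega_{l+1}$ each $S_j^{[i]}$ satisfies
$$\begin{aligned}\operatorname{Im}a^{[i]}(e+iy)&\le C_1&&\text{for }y\ge\eta_l,\\ \operatorname{Im}a^{[i]}(e+iy)&\ge c_0/8&&\text{for }\eta_l\le y\le\delta/2.\end{aligned}\tag{3.7}$$

Condition on any $S_j^{[i]}$ satisfying (3.7). Lemma 3.1 gives $\|\phi_i-a^{[i]}\|_r\le C_r(ny)^{-\theta}$ at $e+iy$ for $y\ge\eta_l$. Hence, for $\eta_l\le y\le\delta/2$, we have $\operatorname{Im}\phi_i\ge c_0/16$ except with probability $C_D(ny)^{-D}$. For $y>\delta/2$ we have $|G_{ii}|\le2/\delta$. So $G_{ii}$ satisfies (3.2) conditionally, and all conditional moments of $\beta_i(e+i\eta_l)$ are bounded.

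Now (3.6) and the Minkowski and Cauchy–Schwarz inequalities yield
$$\big\|(a-\alpha)(e+i\eta_l)\,\mathbb 1_{\Omega_{l+1}}\big\|_r\le C_r(n\eta_l)^{-\theta}.$$
By Markov's inequality, $P(\Omega_{l+1}\setminus\Omega_l)\le C_D(n\eta_l)^{-D}$. Summing over $l$ gives $P(\Omega_0^c)\le C_DN^{-D}$. On $\Omega_0$, Lemma 3.1 applies to $S_j$, and (3.3) follows.

Finally, (3.3) with $j=n-k-1$ and (3.5) show that $G^{(k)}_{ii}$ satisfies (3.2) with $e=E$ and $\eta=1/n$. This proves (3.4). □

### 3.2. A resolvent bound in every direction

**Lemma 3.3.** *Assume* **(A)**. *For fixed $k$ and $r$,*
$$\sup_{|q|=1}\big\|q^TR_{n-k}(E+i/n)q\big\|_r\le C_r .$$

*Proof.* We verify (3.2). Put $n'=n-k$ and $z=E+iy$. It suffices to treat $y\le\delta/2$ with $N=ny$ larger than a constant. Let
$$a=\alpha(n'/n,z),\qquad b=(1+a)^{-1},\qquad z_j=z-(n'-j)b/n .$$
Here $j_0\le j\le n'$, with $j_0=\lceil(1-\delta')n\rceil$. The constant $\delta'\in(0,\delta]$ is so small that all $z_j$ lie in $\mathcal D$. Since $\operatorname{Im}b\le-c$,
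$$N_j:=n\operatorname{Im}z_j\ge N+c(n'-j).$$
The equation $\mathcal P_{t,w}(a)=0$ is equivalent to $w-tb=-\gamma_n/a$. Therefore $\alpha(j/n,z_j)=a$ for all $j$.

Put $Q_j=q^TR_j(z_j)q$. Since $\operatorname{Im}z_{j_0}\ge c$, we have $|Q_{j_0}|\le C_0$ deterministically. For the step from $j$ to $j+1$, write
$$F=R_j(z_{j+1}),\qquad \beta=\big(1+n^{-1}x_{j+1}^TFx_{j+1}\big)^{-1}.$$
Because $|z_{j+1}-z_j|\le C/n$,
$$n^{-1}|Fq|^2\le Cn^{-1}|R_j(z_j)q|^2=C\operatorname{Im}Q_j/N_j . \tag{3.8}$$
We have $F-R_j(z_j)=(b/n)F^2-(b/n)^2F^2R_j(z_j)$. Together with the Sherman–Morrison formula, this gives
$$Q_{j+1}-Q_j=\frac bn\Big(q^TF^2q-(x_{j+1}^TFq)^2\Big)+\frac{b-\beta}{n}(x_{j+1}^TFq)^2+O\big(|Q_j|N_j^{-2}\big). \tag{3.9}$$

Stop at the first $j$ for which $|Q_j|>C_0+1$. By isotropy, the first term in (3.9) is a martingale difference. Before stopping, its $L^r$ norm is at most $C_r/N_j$, by (3.8) and Remark 1.1. By the Burkholder and Doob inequalities, the maximum of the stopped martingale has $L^r$ norm at most
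$$C_r\Big(\sum_jN_j^{-2}\Big)^{1/2}\le C_rN^{-1/2}.$$

Next, use (3.3), the Lipschitz property of $\alpha$, and Remark 1.1. Outside an event of probability $\sum_jC_DN_j^{-D}\le C_DN^{1-D}$, we have for all $j$
$$|\beta-b|\le CN_j^{-\theta/2},\qquad |x_{j+1}^TFq|^2\le N_j^{\theta/4}|Fq|^2 .$$
Then the absolute values of the last two terms of (3.9), summed up to the stopping time, total at most $C\sum_jN_j^{-1-\theta/4}\le CN^{-\theta/4}\le1/2$.

Stopping can therefore occur only if the martingale exceeds $1/2$ or the exceptional event occurs. As $r$ and $D$ are arbitrary, (3.2) follows. □

### 3.3. A CLT for projections onto sample eigenvectors

Fix $k$ and $L$. Let $\mathcal W$ be the span of the eigenvectors of $S_{n-k}$ with eigenvalues in $[E-L/n,E+L/n]$, and let $\Pi_{\mathcal W}$ be the projection onto it. Then
$$\Pi_{\mathcal W}\le(1+L^2)\,n^{-1}\operatorname{Im}R_{n-k}(E+i/n).$$
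So Lemma 3.3 gives
$$\sup_{|q|=1}\big\|\,|\Pi_{\mathcal W}q|\,\big\|_r\le C_rn^{-1/2},\qquad\|\dim\mathcal W\|_r\le C_r. \tag{3.10}$$

**Theorem 3.1.** *Assume* **(A)** *and* **(B)**. *Let the columns of $U$ form an orthonormal basis of $\mathcal W$, chosen measurably from $x_1,\dots,x_{n-k}$. Then the Prokhorov distance between the conditional law of $U^Tx$, given these observations, and $N(0,I_{\dim\mathcal W})$ tends to zero in probability.*

*Proof.* Let $g,g'$ be independent $N(0,I_p)$ vectors, independent of everything else. Let $\mu_r$ be the $r$-th moment of $N(0,1)$. Consider the tensor $T_r=\mathbb Ex^{\otimes r}-\mathbb Eg^{\otimes r}$. Its squared Euclidean norm is
$$|T_r|^2=\mathbb E\langle x,x'\rangle^r-2\,\mathbb E\langle x,g\rangle^r+\mathbb E\langle g,g'\rangle^r .$$
By **(A)**, $|x|^2/p\to1$ in every $L^r$, and all moments of $p^{-1/2}\langle x,x'\rangle$ are bounded. With **(B)**, each of the three expectations is $p^{r/2}(\mu_r+o(1))$. Hence
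$$|T_r|=o(p^{r/4}). \tag{3.11}$$

For a unit vector $u$, we have $\mathbb E_x\langle x,u\rangle^r-\mu_r=\langle T_r,u^{\otimes r}\rangle$. Let $Z_r$ be the supremum of the absolute value of this quantity over unit vectors $u\in\mathcal W$. Choose measurably a unit vector $u\in\mathcal W$ and a sign $\epsilon$ with $\epsilon\langle T_r,u^{\otimes r}\rangle\ge Z_r/2$. If $\mathcal W=\{0\}$, put $u=0$ and $Z_r=0$. Let $(\tilde u,\tilde\epsilon)$ be an independent copy of $(u,\epsilon)$. Then
$$\tfrac12\,\mathbb EZ_r\le|T_r|\,\big|\mathbb E\,\epsilon u^{\otimes r}\big|=|T_r|\big(\mathbb E\,\epsilon\tilde\epsilon\langle u,\tilde u\rangle^r\big)^{1/2}\le|T_r|\big(\mathbb E|\Pi_{\mathcal W}\tilde u|^r\big)^{1/2}.$$
As $\tilde u$ is independent of $\mathcal W$, (3.10) bounds the last factor by $Cn^{-r/4}$. By (3.11), $\mathbb EZ_r\to0$.

Thus every conditional moment of $U^Tx$ is asymptotically Gaussian, uniformly over directions. Since $\dim\mathcal W$ is tight, the method of moments and the Cramér–Wold device complete the proof. □

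### 3.4. Auxiliary limit theorems for corners of the resolvent

Assume **(A)** and **(B)** in this subsection and the next. Put
$$K^{(k)}=(H^{(k)}-E)/\sqrt E,\qquad F^{(k)}(\zeta)=\big(K^{(k)}-\zeta/n\big)^{-1},\quad\operatorname{Im}\zeta>0 .$$
Let $M_n^{k,s}$ be the upper left $s\times s$ block of $F^{(k)}$. Let $\Xi_n$ be the eigenvalue process of $nK^{(0)}$, which is a deterministic dilation of $\mathcal X_n$. Define $\tau$ and $m$ by
$$\tau=\frac{E+1-\gamma}{\sqrt E}\in(-2,2),\qquad m^2+\tau m+1=0,\quad\operatorname{Im}m>0 .$$
In particular, $|m|=1$.

At $(t,w,\gamma_n)=(1,E,\gamma)$, the number $b=(1+\alpha)^{-1}$ solves $b^2-(E+1-\gamma)b+E=0$. Hence $-b/\sqrt E=m$. So (3.3) and (3.5) show that the diagonal entries of $F^{(k)}(iy)$ approach $m$ in probability, as first $n\to\infty$ and then $y\to\infty$.

For the off-diagonal entries, use $\sum_j|F^{(k)}_{ij}(iy)|^2=n\operatorname{Im}F^{(k)}_{ii}(iy)/y$. By exchangeability and (3.4), their second moments are at most $C/y$ for large $y$. Consequently, for each $\varepsilon>0$,
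$$\lim_{y\to\infty}\limsup_{n\to\infty}P\big(\|M^{k,s}_n(iy)-mI\|>\varepsilon\big)=0. \tag{3.12}$$

By (3.10), (3.12) and Theorem 4.1, every subsequence has a further subsequence along which
$$\Xi_n\xrightarrow{\mathcal D}\Xi,\qquad M_n^{k,s}\xrightarrow{\mathcal D}M^{k,s}\quad\text{for all }k,s.$$
We work along such a subsequence. Each limit satisfies $M^{k,s}(iy)\xrightarrow{P}mI$ as $y\to\infty$, so its imaginary part is almost surely positive definite.

Let $M$ be any random matrix Herglotz function with $M(iy)\xrightarrow{P}mI$. Its representation (4.1) has no linear term, and
$$M(\zeta)=mI+\lim_{y\to\infty}\int\Big(\frac1{\xi-\zeta}-\frac1{\xi-iy}\Big)\sigma_M(d\xi)\quad\text{in probability}. \tag{3.13}$$
So the law of the spectral measure $\sigma_M$ determines the law of $M$. Call a random matrix-valued function or measure *spherical* if its law is invariant under conjugation by every fixed orthogonal matrix. By (3.13), $M$ is spherical if and only if $\sigma_M$ is.

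**Lemma 3.4.** *Let $s\ge2$ and $M=M^{0,s}$. Define the symmetric matrix function $Q$ by*
$$Q_{11}=-\tau-\frac1{M_{11}},\qquad Q_{1a}=-\frac{M_{1a}}{M_{11}},\qquad Q_{ab}=M_{ab}-\frac{M_{1a}M_{1b}}{M_{11}}\quad(a,b\ge2). \tag{3.14}$$
*Then $M$ and $Q$ are both spherical. Moreover,*
$$\sigma_M\overset{\mathcal D}=\sum_{\xi\in\Xi}\delta_\xi\,g_\xi g_\xi^T, \tag{3.15}$$
*where points are counted with multiplicity, and the $g_\xi$ are i.i.d. $N(0,I_s)$ and independent of $\Xi$.*

*Proof.* Let $(\xi_l,v_l)$ be the eigenpairs of $nK^{(k)}$. For vectors $q_1,\dots,q_s$, the matrix function $(q_a^TF^{(k)}q_b)_{a,b}$ has spectral measure
$$\sigma_n^{(k)}[q_1,\dots,q_s]=\sum_l\delta_{\xi_l}\big(n\langle q_a,v_l\rangle\langle q_b,v_l\rangle\big)_{a,b}.$$
We call the numbers $\sqrt n\langle q,v_l\rangle$ the *scores* of $q$. We use two kinds of random vectors. For each kind, the scores in a window $|\xi_l|\le L$ are asymptotically i.i.d. $N(0,1)$ given $x_{k+1},\dots,x_n$, in the sense of Theorem 3.1.

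*Rows.* For $a\le k$, let $h_a=(H_{ai}/\sqrt E)_{i>k}$. Its scores are $\sqrt{\lambda_l/E}\,\langle x_a,u_l\rangle$. Here $\lambda_l=E+\sqrt E\,\xi_l/n$, and the $u_l$ are the corresponding orthonormal eigenvectors of $n^{-1}\sum_{i>k}x_ix_i^T$. Theorem 3.1 applies.

*Signed subsamples.* Let $\omega=d^{-1/2}\sum_{j\le d}\epsilon_je_{I_j}$. The $\epsilon_j$ are uniform signs and the $I_j$ are uniform on $\{k+1,\dots,n\}$, all independent of each other and of the data. The scores of $\omega$ in the window form a normalized sum of $d$ conditionally i.i.d. centered vectors, with covariance $\frac n{n-k}I$. The leverages
$$Y_i=n\sum_{|\xi_l|\le L}v_l(i)^2\le C\operatorname{Im}G^{(k)}_{ii}(E+i/n)$$
have bounded moments, by (3.4). The fourth-moment Lyapunov ratio is $d^{-1}(n-k)^{-1}\sum_iY_i^2$. It tends to zero in probability whenever $d=d_n\to\infty$, so the CLT holds in that case.

Now take any list of coordinate vectors, distinct rows, and independent signed subsamples with $d_n\to\infty$. Its random members are conditionally independent. The scores of coordinate vectors, and the number of points in each window, are tight. Therefore *the limit law of $\sigma_n^{(k)}$ is unchanged if the scores of all random members are replaced by independent $N(0,1)$ variables.* We use this three times.

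*Step 1.* The block Schur formula gives
$$-\big(M_n^{k,s}(\zeta)\big)^{-1}=\big(h_a^TF^{(k+s)}(\zeta)h_b\big)_{k<a,b\le k+s}-\frac{\gamma-E}{\sqrt E}I+o_P(1),$$
because $H_{ab}\xrightarrow{P}\gamma\delta_{ab}$. The spectral measure of the first term on the right has a spherical limit, since its scores may be replaced by Gaussian ones. The function $-\tau I-(M^{k,s})^{-1}$ has this spectral measure and tends to $mI$ along the imaginary axis. By (3.13) it is spherical. Hence $M^{k,s}$ is spherical for all $k$ and $s$.

*Step 2.* Start from $s$ distinct coordinate vectors, and replace some of them by independent signed subsamples with $d$ fixed. With probability tending to one, all indices involved are distinct. Let $s'$ be their number. By exchangeability, the resulting spectral measure is then distributed as
$$O^T\sigma_n^{(k)}[e_{k+1},\dots,e_{k+s'}]\,O,$$
where $O$ is an independent $s'\times s$ matrix with orthonormal columns. By Step 1, its limit has the law of $\sigma_{M^{k,s}}$. A diagonal argument shows that this remains true if $d=d_n\to\infty$ slowly enough. Taking $k=0$ and replacing all $s$ vectors proves (3.15).

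*Step 3.* By the Schur formula for the first index, $Q$ is the limit in law of the matrix function built from $F^{(1)}$ and $h_1,e_2,\dots,e_s$, apart from a real constant in the entry $(1,1)$. Thus $\sigma_Q$ is the limit of $\sigma^{(1)}_n[h_1,e_2,\dots,e_s]$.

This limit does not change if $h_1$ is replaced by a signed subsample with $d_n\to\infty$. By Step 2 it has the law of $\sigma_{M^{1,s}}$, which is spherical. Since (3.14) gives $Q(iy)\xrightarrow{P}mI$, the function $Q$ is spherical by (3.13). □

### 3.5. Proof of Theorem 2.1

We show that the law of $\Xi$ depends only on $\tau$.

*Step 1: unitary invariance.* Let $M=M^{0,s}$ with $s\ge2$, and define
$$\Theta(M)=(M-mI)(M-\bar mI)^{-1}.$$
By (3.15), $M$ is meromorphic on $\mathbb C$, and real symmetric on $\mathbb R$ away from its poles. At such real points $\Theta(M)$ is symmetric and unitary. Being meromorphic and bounded on the real axis, it is analytic at $0$. Write $\Theta_s$ for its value there. The same considerations apply to $\Theta(Q)$.

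For $\varphi\in\mathbb C^s$ put $\psi=Q\varphi$. Define $\varphi',\psi'$ by changing only the first coordinates:
$$\varphi'_1=\tau\varphi_1+\psi_1,\qquad\psi'_1=-\varphi_1 .$$
Substitution in (3.14) gives $\psi'=M\varphi'$. Since $m^2+\tau m+1=0$,
$$\psi_1'-m\varphi'_1=-m(\psi_1-m\varphi_1),$$
and the same identity holds with $\bar m$ in place of $m$. The matrix $\Theta(Q)$ maps $\psi-\bar m\varphi$ to $\psi-m\varphi$, and likewise for $\Theta(M)$ with primes. Hence
$$\Theta(M)=\Delta\,\Theta(Q)\,\Delta,\qquad\Delta=\operatorname{diag}(-m,1,\dots,1). \tag{3.16}$$

Let $\mathcal G$ be the closed group of those $U\in U(s)$ for which $U\Theta_sU^T\overset{\mathcal D}=\Theta_s$. By Lemma 3.4 and (3.16), $\mathcal G$ contains both $O(s)$ and $\Delta O(s)\Delta^{-1}$. With $J_{ab}$ denoting the matrix units, its Lie algebra contains $\mathfrak{so}(s)$ and
$$\Delta(J_{12}-J_{21})\Delta^{-1}=-\operatorname{Re}m\,(J_{12}-J_{21})-i\operatorname{Im}m\,(J_{12}+J_{21}).$$
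As $\operatorname{Im}m>0$, it contains $i(J_{12}+J_{21})$. The orthogonal conjugates of this matrix span all purely imaginary symmetric matrices of trace zero. Therefore $\mathcal G\supset SU(s)$.

Every symmetric unitary matrix has the form $UU^T$ with $U$ unitary. It follows that
$$\Theta_s\overset{\mathcal D}=\chi\,VV^T, \tag{3.17}$$
where $\chi$ is a measurably chosen $s$-th root of $\det\Theta_s$, and $V$ is an independent Haar element of $SU(s)$.

*Step 2: the determinant.* Realize $M^{0,s}$ as the corner of $M^{0,s+1}$, and write
$$\Theta_{s+1}=\begin{pmatrix}A&f\\ f^T&\nu\end{pmatrix}.$$
The last row of a Haar element of $SU(s+1)$ is uniform on the complex unit sphere. So, by (3.17), $\nu$ is independent of $\det\Theta_{s+1}$. It is distributed as $\sum_jw_j^2$, with $w$ uniform on the unit sphere of $\mathbb C^{s+1}$. In particular, $\nu\ne1$ almost surely.

Passing to the corner amounts to setting the last coordinate of the input vector $\varphi$ to zero. Equivalently, the last coordinates of $\psi-m\varphi$ and $\psi-\bar m\varphi$ are equated. Solving this relation for $\operatorname{Im}\zeta>0$ and letting $\zeta\to0$ gives $\Theta_s=A+ff^T/(1-\nu)$. Therefore
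$$(\nu-1)\det\Theta_s=\det(\Theta_{s+1}-J_{s+1,s+1})=(1-\bar\nu)\det\Theta_{s+1}. \tag{3.18}$$

Write $(1-\bar\nu)/(1-\nu)=e^{i\vartheta_s}$ with $|\vartheta_s|<\pi$. Representing $w$ as a normalized complex Gaussian vector shows that $\sqrt s\,\nu$ has a nondegenerate circular Gaussian limit. So $\sqrt s\,\vartheta_s$ has a nondegenerate normal limit. Let $h\ne0$ be an integer and $\vartheta'_s$ an independent copy of $\vartheta_s$. By Fatou's lemma,
$$\liminf_{s\to\infty}s\big(1-|\mathbb Ee^{ih\vartheta_s}|^2\big)=\liminf_{s\to\infty}s\,\mathbb E\big(1-\cos h(\vartheta_s-\vartheta_s')\big)>0 .$$
Iterating (3.18), we obtain
$$\big|\mathbb E(\det\Theta_s)^h\big|\le\prod_{j\ge s}\big|\mathbb Ee^{ih\vartheta_j}\big|=0 .$$
Thus $\det\Theta_s$ is uniform on the circle. By (3.17), $\Theta_s\overset{\mathcal D}=UU^T$ with $U$ Haar in $U(s)$.

*Step 3: recovery of the points.* Almost surely, $1$ is not an eigenvalue of $\Theta_s$. Hence $M$ is analytic at $0$, and
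$$M(0)=(I-\Theta_s)^{-1}(mI-\bar m\Theta_s)$$
has a law depending only on $s$ and $\tau$. By (3.15), $\Xi$ has no point at $0$. Also $\sum_{\xi\in\Xi}\xi^{-2}<\infty$, because $\sigma_M$ integrates $(1+\xi^2)^{-1}$.

Attach an infinite sequence $(g_{\xi,a})_{a\ge1}$ of independent $N(0,1)$ variables to each point of $\Xi$, and put
$$Z_{ab}=\sum_{\xi\in\Xi}\frac{g_{\xi,a}\,g_{\xi,b}}{\xi},\qquad a\ne b .$$
Given $\Xi$, these Gaussian chaos series converge in every $L^r$. The series $\sum_\xi g_{\xi,a}g_{\xi,b}/(\xi-iy)$ has conditional second moment $\sum_\xi(\xi^2+y^2)^{-1}$, which tends to zero as $y\to\infty$. So (3.13) at $\zeta=0$ and (3.15) show that $(Z_{ab})_{a\ne b\le s}$ has the law of the off-diagonal part of $M(0)$. The law of the whole array $Z$ therefore depends only on $\tau$.

For $r\ge4$,
$$\mathbb E\big[Z_{12}Z_{23}\cdots Z_{r1}\mid\Xi\big]=\sum_{\xi\in\Xi}\xi^{-r}.$$
Products over disjoint cycles are conditionally i.i.d. By the strong law, these power sums are measurable functions of $Z$. They are the moments of the finite, compactly supported measure $\sum_\xi\xi^{-4}\delta_{1/\xi}$, so they determine $\Xi$. Hence the law of $\Xi$ depends only on $\tau$.

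*Step 4: identification.* Standard Gaussian vectors satisfy **(A)** and **(B)**. Apply the above to them, with the same $\gamma$ and $E$, and with $p\ne n$. Theorem 4.2 then identifies every subsequential limit of $\mathcal X_n$ as Sine$_1$.

By (3.10), the number of points of $\mathcal X_n$ in a bounded interval has bounded moments of all orders. This gives the convergence of the correlation functions and completes (a). Part (b) is (3.15) after the same dilation; the case $s=1$ follows from $s=2$. □

### 3.6. Proof of Corollary 2.1

*Condition* **(A)** *in cases* (i) *and* (ii). Let $\Pi$ have rank $k$, and let $C_k$ be the Poincaré constant of $\Pi x$. In case (ii), $C_k\le C_P$. In case (i), $\Pi x$ is isotropic and log-concave in dimension $k$, so $C_k\le C\log(k+1)$ by Theorem 4.3.

Apply Theorem 4.3 to the function $|\Pi x|$. Since $\mathbb E|\Pi x|^2=k$, we get $\||\Pi x|-\sqrt k\|_r\le C(r)\sqrt{C_k}$. Hence
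$$\big\|\,|\Pi x|^2-k\,\big\|_r\le C(r)\big(\sqrt{kC_k}+C_k\big).$$
So **(A)** holds with $\theta=1/3$.

*Condition* **(B)** *in cases* (i) *and* (ii). For log-concave vectors this is the subject of [20]. We include a short proof using the Stein kernel of [11]. In both cases $x$ has Poincaré constant $C_P\le C\log p$. For smooth vector fields $f$,
$$|\mathbb E\langle x,f(x)\rangle|\le\big(C_P\,p\;\mathbb E\|\nabla f(x)\|_{HS}^2\big)^{1/2}.$$
By the Riesz representation theorem there is a matrix $T=T(x)$ with
$$\mathbb E\langle x,f(x)\rangle=\mathbb E\langle T,\nabla f(x)\rangle,\qquad\mathbb E\|T\|^2_{HS}\le C_Pp .$$

Let $W=p^{-1/2}\langle x,x'\rangle$, and let $\phi$ be smooth with bounded first and second derivatives. Given $x'$, apply the identity to $f=x'\phi(W)$ and to $f=x\phi'(W)$. This gives
$$\mathbb EW\phi(W)=p^{-1}\mathbb E\big[x'^TTx'\,\phi'(W)\big],$$
$$\mathbb E|x|^2\phi'(W)=\mathbb E\big[\operatorname{tr}T\,\phi'(W)\big]+p^{-1/2}\mathbb E\big[x^TTx'\,\phi''(W)\big].$$
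The Poincaré inequality and isotropy yield
$$\mathbb E|x'^TTx'-\operatorname{tr}T|\le2C_P\sqrt p,\qquad \mathbb E|x^TTx'|\le p\sqrt{C_P},\qquad\mathbb E\big||x|^2-p\big|\le2\sqrt{C_Pp}.$$
Therefore $\mathbb E[W\phi(W)-\phi'(W)]=O(p^{-1/2}\log p)$. Since $\mathbb EW^2=1$, Stein's characterization of the normal law gives **(B)**.

*Case* (iii). Fix an even integer $r$. Once $k_n\ge2r$, the $r$-th moments in **(A)** equal those for independent signs. For independent signs, hypercontractivity gives **(A)** with $\theta=1/2$. Likewise, each fixed moment of $p^{-1/2}\langle x,x'\rangle$ eventually equals that of a normalized sum of $p$ independent signs. This gives **(B)**. □

## 4. Appendix: known results used in Section 3

A *matrix Herglotz function* is a holomorphic function on the upper half-plane whose values are complex symmetric $s\times s$ matrices with positive semidefinite imaginary part. We use the topology of locally uniform convergence. The following facts are classical; see [16], and [1] for the scalar probabilistic setting.

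**Theorem 4.1.** *Every matrix Herglotz function has a unique representation*
$$M(\zeta)=A+B\zeta+\int\Big(\frac1{\xi-\zeta}-\frac{\xi}{1+\xi^2}\Big)\sigma_M(d\xi). \tag{4.1}$$
*Here $A$ is real symmetric, $B=\lim_{y\to\infty}M(iy)/(iy)$, and $\sigma_M$ is a positive semidefinite matrix measure that integrates $(1+\xi^2)^{-1}$. The map $M\mapsto\sigma_M$ is continuous into the vague topology. For fixed $y$ and $C$, the set $\{M:\|M(iy)\|\le C\}$ is compact. If $\operatorname{Im}M$ is positive definite at one point, then it is positive definite everywhere.*

The next statement is the case $\beta=1$ of the bulk limit of Jacquot and Valkó [17], in our normalization.

**Theorem 4.2.** *If $x$ is $N(0,I_p)$, $p\ne n$, $p/n\to\gamma\in(0,\infty)$ and $E\in(\lambda_-,\lambda_+)$, then $\mathcal X_n\xrightarrow{\mathcal D}\mathrm{Sine}_1$.*

The first assertion below is due to Klartag [22]. The second is the standard consequence of exponential concentration under a Poincaré inequality, due to Gromov and Milman.

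**Theorem 4.3.** *An isotropic log-concave vector in $\mathbb R^k$ has Poincaré constant at most $C\log(k+1)$, with $C$ universal. If $x$ has Poincaré constant $C_P$ and $f$ is $1$-Lipschitz, then $\|f(x)-\mathbb Ef(x)\|_r\le Cr\sqrt{C_P}$ for all $r\ge1$.*
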